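\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Mat}{M}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[Artinian rings and determinants]
{Artinian rings and Fuglede--Kadison determinants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
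Let $G$ be a group, let $K$ be a conjugation-stable subfield of $\C$,
and let $\cR(KG)$ be the least $*$-regular ring of affiliated
operators that contains $KG$. When the finite subgroups of $G$ have
bounded order, the strong Atiyah conjecture implies that $\cR(KG)$ is
Artinian. Suppose that $G$ is built from finite groups and locally
indicable groups by extensions and directed unions. We prove that if
$\cR(KG)$ is Artinian, then $\log^+|x|$ has finite trace for every
$x\in\cR(KG)$, and so every matrix over $KG$ is of determinant class.
This establishes the determinant class conjecture, with arbitrary
complex coefficients, for all virtually locally indicable groups, in
particular for all one-relator groups, and for elementary amenable
groups with finite subgroups of bounded order. Neither soficity nor any
arithmetic property of the coefficients is used. We also find the
asymptotics of determinants twisted by a homomorphism onto $\Z$.
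\end{abstract}

\keywords{Atiyah conjecture, determinant class, locally indicable group}
\subjclass[2020]{Primary: 16S34; Secondary: 20C07, 46L10, 47C15}
\maketitle

\section{Introduction}\label{Sintro}

Throughout, rings are unital, $\Mat_n(R)$ is the ring of $n\times n$
matrices over $R$, and $K$ is a subfield of $\C$ that is stable under
complex conjugation. For a group $G$ we write $\cN(G)$ for the group
von Neumann algebra, $\tr$ for its canonical trace, and $\cU(G)$ for
the algebra of operators affiliated to $\cN(G)$
\cite[Chapters 1 and 8]{Lueck02}. The trace is extended to matrices by
summing over the diagonal, so that $\tr(I_n)=n$. If $H\le G$, then
$\cU(H)$ is regarded as a subring of $\cU(G)$.

A ring $R$ is regular if $x\in xRx$ for all $x\in R$; a regular ring is
Artinian precisely when it is semisimple. A subring of $\cU(G)$ is
$*$-regular if it is regular and stable under taking adjoints. Linnell
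and Schick proved that an intersection of such subrings is again
$*$-regular \cite[Proposition 3.1]{LS}. Hence there is a least one
containing $KG$, which we denote by $\cR(KG)$.

Suppose that the least common multiple $\lcm(G)$ of the orders of the
finite subgroups of $G$ is finite. The strong Atiyah conjecture over $K$
asserts that the kernel of every matrix over $KG$ has von Neumann
dimension in $\frac1{\lcm(G)}\Z$. The next result is contained in
\cite[Theorem 1.5]{LS}, since the semisimple ring constructed there is
stable under adjoints and therefore contains $\cR(KG)$.

\begin{Prop}\label{PLS}
If $\lcm(G)<\infty$ and $G$ satisfies the strong Atiyah conjecture over
$K$, then $\cR(KG)$ is a semisimple Artinian ring.
\end{Prop}

This is a qualitative statement. It says nothing about how unbounded
the elements of $\cR(KG)$ can be, or equivalently about how much
spectrum a matrix over $KG$ can have near $0$. Our aim is to obtain such
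information from the Artinian property.

\begin{Def}
Let $\cH(G)$ be the set of $x\in\cU(G)$ with $\tr(\log^+|x|)<\infty$.
Let $A$ be a square matrix over $\cH(G)$, and let $\sigma$ be the
spectral measure of $|A|$ with respect to $\tr$. The
\emph{Fuglede--Kadison determinant} of $A$ is
\[
\Delta(A)=\exp\int_{[0,\infty)}\log t\,d\sigma(t)\in[0,\infty),
\]
and $A$ is of \emph{determinant class} if
$\int_{(0,1]}\log t\,d\sigma(t)>-\infty$.
\end{Def}

Rectangular matrices are made square by adding zeros. Haagerup and
Schultz showed that $\cH(G)$ is a subring of $\cU(G)$ \cite{HS}.
Determinant class is the condition under which $L^2$-torsion is defined,
and the determinant class conjecture predicts that all matrices over
$\Z G$ satisfy it \cite{Schick01}, \cite[Chapters 3 and 13]{Lueck02}. It
holds for sofic groups \cite{ES}, and algebraic coefficients may be
allowed \cite{DLMSY,Thom}. These proofs approximate by finite matrices
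and use that a nonzero integer has absolute value at least $1$. For
integral matrices they give the stronger determinant conjecture, that
the product of the nonzero singular values, in the sense of Fuglede and
Kadison, is at least $1$. A counterexample to the latter for general
groups has recently been announced \cite{OpenAI}.

The method does not apply to groups that are not known to be sofic, nor
to transcendental coefficients. Such coefficients occur as soon as one
twists by a finite-dimensional representation, and L\"uck asked whether
determinant class survives twisting \cite{Lueck18}. Li and Thom asked
whether injective complex matrices over amenable groups have positive
determinant \cite[Question 3.13]{LT}; for certain wreath products they
need not \cite{WWY}. Positive answers are classical for $\Z^n$, and for
free groups they follow from \cite{SS}.

A group is \emph{locally indicable} if each of its nontrivial finitely
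generated subgroups maps onto $\Z$. Our first theorem is

\begin{Thm}\label{Tmain}
Let $G$ have a locally indicable subgroup of finite index. Then
$\cR(\C G)$ is a semisimple Artinian subring of $\cH(G)$, and every
matrix over $\C G$ is of determinant class.
\end{Thm}

That $\cR(\C G)$ is Artinian is due to Jaikin-Zapirain and
L\'opez-\'Alvarez \cite{JL}; what is new is the inclusion in $\cH(G)$.
We do not use their theorem, and our argument gives a short proof of it
along the way. Theorem \ref{Tmain} applies to all one-relator groups
(see \cite{Howie} in the torsion-free case and \cite{Wise} otherwise),
to virtually special groups and to virtually poly-free groups. As far as
we know, the conclusion is new for one-relator groups even over $\Z$,
and over $\C$ it is new even for right-angled Artin groups. Since a
twisted matrix is again a matrix over $\C G$, L\"uck's question has a
positive answer for all these groups and all finite-dimensional
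representations.

To state the general result we need a larger class of groups.

\begin{Def}
Let $\cX$ be the smallest class of groups that contains the finite
groups and the locally indicable groups, and is closed under extensions
and directed unions.
\end{Def}

\begin{Thm}\label{Tclass}
Let $G\in\cX$. If $\cR(KG)$ is Artinian, then $\cR(KG)\subseteq\cH(G)$,
and every matrix over $KG$ is of determinant class.
\end{Thm}

Thus within $\cX$, for groups with $\lcm(G)<\infty$, the strong Atiyah
conjecture implies the determinant class conjecture. Linnell's class
$\mathcal C$ is the smallest class containing the free groups that is
closed under directed unions and under extensions with elementary
amenable quotient. It is contained in $\cX$, and its members with
$\lcm(G)<\infty$ satisfy the strong Atiyah conjecture over $\C$
\cite[Theorem 1.5]{Linnell93}. So Proposition \ref{PLS} and Theorem
\ref{Tclass} give

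\begin{Cor}\label{CC}
If $G\in\mathcal C$ and $\lcm(G)<\infty$, then every matrix over $\C G$
is of determinant class. In particular, the question of Li and Thom has
a positive answer for elementary amenable groups with $\lcm(G)<\infty$.
\end{Cor}

The Artinian hypothesis cannot be dropped. The group $G=\Z/2\wr\Z$ lies
in $\cX$, and there is a self-adjoint $T\in\C G$ whose eigenvalues are
dense in an interval \cite{GZ}. The upper semicontinuous function
$\lambda\mapsto\Delta(T-\lambda)$ therefore vanishes on a dense
$G_\delta$ subset of that interval, and this subset contains numbers
that are not eigenvalues. Nor can the logarithm be replaced by a power,
because Novikov--Shubin invariants can vanish for locally indicable
groups \cite{KV}.

Two limitations should be stated. We do not prove the strong Atiyah
conjecture for any group for which it was open. Also our lower bounds
for determinants depend on the matrix, and we do not obtain the bound
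$1$ of the determinant conjecture.

The proof is an induction on the complexity of a rational expression.
This idea is due to Hughes \cite{Hughes}; it was systematized in
\cite{DHS} and applied to the Atiyah conjecture in \cite{JL}. We combine
it with the linear representations of rational series familiar from
automata theory \cite{BR}, and with a form of Jensen's formula, whose
use for determinants goes back to Arveson \cite{Arveson}; compare
\cite{Deninger}. Theorems \ref{Tmain} and \ref{Tclass} are both deduced
from the extension theorem, Theorem \ref{Textension}, in Section
\ref{Sproofs}. Section \ref{Stwisted} contains applications to twisted
determinants and to Brown measures.

\section{Proofs}\label{Sproofs}

Let $\cM$ be a von Neumann algebra with a faithful normal finite trace,
and let $\cU(\cM)$ be its algebra of affiliated operators. This is a
regular ring in which an element with zero right annihilator is
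invertible. Define $\cH(\cM)$ and $\Delta$ as in Section \ref{Sintro}.
We use the following facts from \cite[\S2]{HS}.
\begin{enumerate}[\normalfont(H1)]
\item $\cH(\cM)$ is a $*$-subalgebra of $\cU(\cM)$ containing $\cM$, on
which $\Delta$ is multiplicative. An element $x$ is a unit of
$\cH(\cM)$ if and only if $\Delta(x)>0$.
\item Each $x\in\cH(\cM)$ has a \emph{Brown measure} $\mu_x$ on $\C$. It
has mass $\tr(1)$, the function $\log^+|\lambda|$ is
$\mu_x$-integrable, and
\[
\log\Delta(x-w)=\int\log|\lambda-w|\,d\mu_x(\lambda)
\qquad\text{for all }w\in\C.
\]
\item If $p$ is a projection and $xp=pxp$, then $\Delta(x)$ is the
product of the determinants of $pxp$ and $(1-p)x(1-p)$, and $\mu_x$ is
the sum of their Brown measures. These are computed in the corner
algebras, with the restricted trace.
\end{enumerate}
By (H1), $\Mat_n(\cH(\cM))=\cH(\Mat_n(\cM))$, and
$e\cH(\cM)e=\cH(e\cM e)$ for a projection $e$. For $H\le G$ we have
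$\cH(H)=\cH(G)\cap\cU(H)$.

We shall also use two elementary properties of a regular subring $R$ of
a ring $S$. An element of $R$ that is invertible in $S$ is invertible in
$R$. If $S$ is semisimple then so is $R$, because $R$ has no infinite
family of nonzero orthogonal idempotents
\cite[Corollary 2.16]{Goodearl}.

Let $\cA_K$ denote the class of groups $G$ for which $\cR(KG)$ is
Artinian and contained in $\cH(G)$.

\begin{Lem}\label{Lbasic}
Let $G$ be a group and let $H\le G$.
\begin{enumerate}[\normalfont(a)]
\item $\cR(KH)\subseteq\cR(KG)$. Hence if $\cR(KG)$ is Artinian then so
is $\cR(KH)$, and if $G\in\cA_K$ then $H\in\cA_K$.
\item If $G$ is the directed union of subgroups $G_i$, then
$\cR(KG)=\bigcup_i\cR(KG_i)$.
\item If $H\in\cA_K$ and $H$ has finite index in $G$, then
$G\in\cA_K$.
\item If $\cR(KG)\subseteq\cH(G)$, then every matrix over $\cR(KG)$ is
of determinant class.
\end{enumerate}
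\end{Lem}
\begin{proof}
The ring $\cR(KG)\cap\cU(H)$ is $*$-regular and contains $KH$, which
gives (a). The union in (b) is $*$-regular and contains $KG$, so (b)
follows from (a).

For (c) we may assume by (a) that $H$ is normal. Conjugation by $G$
preserves $S=\cR(KH)$, so $T=\sum_{g\in G}Sg$ is a subring of $\cH(G)$.
It is a homomorphic image of a crossed product of $S$ with $G/H$, and is
therefore semisimple by Maschke's theorem. Since $T$ is stable under
adjoints and contains $KG$, it contains $\cR(KG)$.

For (d), let $R=\cR(KG)$ and $A\in\Mat_n(R)$. The ring $\Mat_n(R)$ is
$*$-regular, so it contains the projection $p$ onto $\ker A$. The matrix
$A^*A+p$ is invertible in $\Mat_n(\cU(G))$ and hence in $\Mat_n(R)$. By
(H1), $\Delta(A^*A+p)>0$, which says that $A$ is of determinant class.
\end{proof}

The next lemma allows us to pass from the vanishing of a formal series
to the vanishing of an operator, although the series need not converge
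in any sense.

\begin{Lem}\label{Lzero}
Let $u$ be a row, $v$ a column and $B$ a square matrix over $\cU(\cM)$,
all of size $n$. Suppose that $1-B$ is invertible and that $uB^kv=0$ for
all $k\ge0$. Then $u(1-B)^{-1}v=0$.
\end{Lem}
\begin{proof}
Adding zeros, we regard $u$ and $v$ as elements of
$U=\Mat_n(\cU(\cM))$. The right annihilator of $uB^k$ in $U$ is $p_kU$
for a projection $p_k$. An element lies in $p_kU$ exactly when its range
projection is at most $p_k$, so $\bigcap_{k\ge0}p_kU=pU$, where
$p=\inf_kp_k$. Clearly $v\in pU$, $up=0$ and $BpU\subseteq pU$.

Thus $(1-B)p$ lies in $pUp$, which is the algebra affiliated to
$p\Mat_n(\cM)p$, and it has zero right annihilator there. So there is
$y\in pUp$ with $(1-B)y=p$. Then $(1-B)^{-1}v=yv\in pU$, and this
element is annihilated by $u$.
\end{proof}

Let $\varphi\colon G\to\Z$ be a homomorphism. For $z\in\C$ with $|z|=1$
there is a trace-preserving $*$-automorphism $\theta_z$ of $\cN(G)$ with
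$\theta_z(g)=z^{\varphi(g)}g$. It extends to $\cU(G)$ and to matrices,
and it preserves $\cH(G)$ and $\Delta$. We say that an element or matrix
$x$ is \emph{homogeneous of degree $j$} if $\theta_z(x)=z^jx$ for all
such $z$. For example, if $N\le\ker\varphi$, then the elements of
$\cU(N)g$ are homogeneous of degree $\varphi(g)$.

Fix a nonzero projection $e\in\cN(G)$ of degree $0$, put
$\cH=e\cH(G)e$, and let $\cH_j$ be the set of homogeneous elements of
degree $j$ in $\cH$. We write $1$ for the identity of $\cH$ and of its
matrix rings.

\begin{Lem}\label{LJensen}
If $B\in\Mat_n(\cH_1)$ and $t>0$, then
\[
\log\Delta(1-tB)=\int\log^+(t|\lambda|)\,d\mu_B(\lambda).
\]
In particular $\Delta(1-B)\ge1$, and $1-B$ is invertible in
$\Mat_n(\cH)$.
\end{Lem}
\begin{proof}
For $|z|=1$ we have $\theta_z(1-tB)=1-ztB$, so by (H2)
\[
\log\Delta(1-tB)=\log\Delta(1-ztB)
=\int\log|1-zt\lambda|\,d\mu_B(\lambda).
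\]
The integrand is at most $\log(1+t|\lambda|)$, which is integrable. We
may therefore average over the circle $|z|=1$ under the integral sign,
and by Jensen's formula the average of $\log|1-zt\lambda|$ is
$\log^+(t|\lambda|)$. The last assertion follows from (H1).
\end{proof}

Let $\cS$ be the ring of formal series $\sum_{j\ge m}x_j$, where
$m\in\Z$ and $x_j\in\cH_j$; we call the $x_j$ the \emph{terms} of the
series. Identify a homogeneous element $x$ with $(x,x)\in\cH\times\cS$.
If $B\in\Mat_n(\cH_1)$, then $1-B$ is invertible over $\cH\times\cS$: in
the first factor by Lemma \ref{LJensen}, and in the second with inverse
$\sum_kB^k$. Define $\cF$ to be the set of all elements
\begin{equation}\label{Erep}
u(1-B)^{-1}v\in\cH\times\cS,
\end{equation}
where $n\ge1$, $B\in\Mat_n(\cH_1)$, and $u$ and $v$ are a homogeneous
row and a homogeneous column over $\cH$, of any degrees. The terms of
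the second component of \eqref{Erep} are the elements $uB^kv$.

\begin{Lem}\label{Lseries}
Suppose that $\cH_1$ contains a unit $s$ of $\cH$. Then
\begin{enumerate}[\normalfont(a)]
\item $\cF$ is a subring of $\cH\times\cS$ containing all homogeneous
elements.
\item If $(x,0)\in\cF$, then $x=0$.
\item If $(x,f)\in\cF$, $f\ne0$, and the nonzero term of lowest degree
in $f$ is a unit of $\cH$, then $(x,f)$ is a unit of $\cF$.
\end{enumerate}
\end{Lem}
\begin{proof}
Homogeneous elements are obtained by taking $B=0$, and $\cF$ is closed
under negation. Call $\deg u+\deg v$ the order of the representation
\eqref{Erep}. Replacing $(u,B,v)$ by $(us^r,s^{-r}Bs^r,s^{-r}v)$ changes
neither the element nor the order, and lets us prescribe either $\deg u$
or $\deg v$.

Given two representations $(u,B,v)$ and $(u',B',v')$, arrange that
$\deg v+\deg u'=1$. The product of the two elements is then represented
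by
\[
\begin{pmatrix}u&0\end{pmatrix},\qquad
\begin{pmatrix}B&vu'\\0&B'\end{pmatrix},\qquad
\begin{pmatrix}0\\v'\end{pmatrix},
\]
and the order of this representation is one less than the sum of the two
orders. In particular, multiplication by the representation $(1,0,1)$ of
$1$ lowers the order by one. So any two elements of $\cF$ have
representations with $\deg u=\deg u'$ and $\deg v=\deg v'$, and the
direct sum of these represents their sum. This proves (a), and (b) is
Lemma \ref{Lzero}.

For (c), let $(u,B,v)$ represent $(x,f)$, and note that
\[
u(1-B)^{-1}v=uv+uB(1-B)^{-1}v.
\]
If $uv=0$, we may thus replace $u$ by $uB$. After finitely many such
steps, $c=uv$ is the lowest nonzero term of $f$. Its inverse is
homogeneous of degree $-\deg u-\deg v$, so $B'=B-vc^{-1}uB$ has entries
in $\cH_1$. Hence $1-B'$ is invertible over $\cH\times\cS$, and the
Schur complement formula gives
\[
\bigl(c+uB(1-B)^{-1}v\bigr)^{-1}
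=c^{-1}-c^{-1}uB(1-B')^{-1}vc^{-1}.
\]
The right-hand side lies in $\cF$ by (a).
\end{proof}

We now come to the main step. It uses the natural (Hessenberg) sum and
product of ordinals. These operations are commutative, associative and
distributive, and they are strictly increasing in each variable, provided
in the case of the product that the other factor is nonzero. The
ordinals below $\omega^\beta$ are closed under natural sums, and those
below $\omega^{\omega^\beta}$ are closed under natural sums and
products. The natural product of powers of $\omega$ is a power of
$\omega$.

\begin{Prop}\label{Pfield}
Let $N$ be a normal subgroup of $G$ such that $Q=G/N$ is locally
indicable, and let $e$ be a nonzero projection in $\cN(N)$. Suppose that
for each $q=Ng\in Q$ we are given a nonzero additive subgroup $E_q$ of
$e\cH(G)e\cap\cU(N)g$, such that $e\in E_1$ and
$E_qE_r\subseteq E_{qr}$, and such that every nonzero element of $E_q$
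has an inverse in $E_{q^{-1}}$ (with respect to the identity $e$). Then
there is a skew field $D\subseteq e\cH(G)e$ with identity $e$ that
contains every $E_q$.
\end{Prop}
\begin{proof}
Let $\Gamma$ be the disjoint union of the sets $E_q\setminus\{0\}$. This
is a group, and we call $q$ the \emph{label} of an element of
$E_q\setminus\{0\}$. In this proof ``unit'' means unit of $e\cH(G)e$.

We define formulas $X$ and their values $[X]\in e\cH(G)e$ recursively. A
\emph{letter} is either an element of $\Gamma$, or a symbol $Y^{-1}$
where $Y$ is a formula whose value is a unit. A \emph{word} is a
nonempty finite formal product of letters, and a \emph{formula} is a
finite ordered formal sum of words, possibly empty. Values are defined in
the obvious way. Formulas are added by concatenation and multiplied by
expanding the product. Since $-e\in\Gamma$, the values of formulas form
a subring $D$ of $e\cH(G)e$. This ring contains every $E_q$, and it
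contains the inverse of each unit that lies in it. It is therefore
enough to prove that the value of every formula is zero or a unit.

Assign ordinal \emph{weights} by
\[
o(\gamma)=1\quad(\gamma\in\Gamma),\qquad
o(Y^{-1})=\omega^{\omega^{o(Y)}},
\]
using natural products for words and natural sums for formulas. Then $o$
takes sums and products of formulas to natural sums and products, and
the weight of a word is a power of $\omega$. All weights are less than
$\varepsilon_0$, so $o(Y)<o(Y^{-1})$. Say that an element is
\emph{lighter} than a letter, word or formula $W$ if it is the value of
a formula of weight less than $o(W)$.

Suppose that $X$ is a formula of least weight whose value is neither
zero nor a unit. Thus
\begin{equation}\label{Eminimal}
\text{every nonzero element that is lighter than $X$ is a unit.}
\end{equation}

\emph{Step 1: normalization.} Define a formula to be \emph{normal} if
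each of its words has the form $Y_1^{-1}\cdots Y_r^{-1}\gamma$, where
$r\ge0$, the $Y_i$ are normal and $\gamma\in\Gamma$, and if $\gamma=e$
in its first word. We claim that for every nonempty formula $Y$ there
are a normal formula $Y'$ and $\gamma\in\Gamma$ with
\[
o(Y')=o(Y),\qquad [Y]=[Y']\gamma.
\]
Conjugating all the $\Gamma$-letters of a formula, at every depth, by an
element of $\Gamma$ preserves weight and normality, and conjugates the
value. By induction on the depth, we may replace each letter $Z^{-1}$ of
$Y$ by $\delta^{-1}(Z')^{-1}$, where $Z'$ is normal and
$[Z]=[Z']\delta$. In each word we then move the $\Gamma$-letters to the
right end by conjugation, and multiply them together (inserting $e$ if
there are none). Finally we take the last letter of the first word out
as a common right factor. None of these operations changes the weight,
and the claim follows. Hence we may assume that $X$ is normal.

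\emph{Step 2: a grading.} Let $L\le Q$ be generated by the labels of all
the $\Gamma$-letters that occur in $X$, at any depth. If $L=1$, then
$[X]$ lies in the skew field $E_1$, which is a contradiction. So there
is a surjection $\varphi\colon L\to\Z$. Let $G_L$ be the preimage of $L$
in $G$, and apply the constructions preceding Lemma \ref{Lseries} to
$G_L$, $\varphi$ and $e$. Thus from now on $\cH=e\cH(G_L)e$.

For $q\in L$, the nonzero elements of $E_q$ are homogeneous units of
$\cH$ of degree $\varphi(q)$. In particular Lemma \ref{Lseries} applies.
A unit that lies in $\cH$ is a unit of $\cH$, because $e\cU(G_L)e$ is
regular and $\cH(G_L)=\cH(G)\cap\cU(G_L)$. Call a formula \emph{flat} if
all its $\Gamma$-letters, at every depth, have degree $0$. By the choice
of $L$, the formula $X$ is not flat.

\emph{Step 3: expansion.} Let $Y$ be either $X$ or a formula that is
inverted somewhere in $X$, so $Y$ is normal and $o(Y)\le o(X)$. We show
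by induction on the depth of $Y$ that there is $f_Y\in\cS$ with
$([Y],f_Y)\in\cF$ and with the following properties.
\begin{enumerate}[\normalfont(i)]
\item If $Y$ is flat, then $f_Y=[Y]\in\cH_0$.
\item If $Y$ is not flat, then every term of $f_Y$ is lighter than $Y$.
\end{enumerate}
The flat case is clear, so assume that $Y$ is not flat.

Consider first a letter $Z^{-1}$ of $Y$. If $Z$ is flat, then the value
of this letter lies in $\cH_0$, and we use it as its own series.
Suppose that $Z$ is not flat. Since $[Z]\ne0$, Lemma \ref{Lseries}(b)
shows that $f_Z\ne0$. By induction its lowest nonzero term is $c=[Z_0]$
for a formula $Z_0$ with $o(Z_0)<o(Z)$, and so $c$ is a unit by
\eqref{Eminimal}. By Lemma \ref{Lseries}(c), we have
$([Z]^{-1},f_Z^{-1})\in\cF$. Each term of $f_Z^{-1}$ is a finite sum of
products of $-e$, $c^{-1}$ and terms of $f_Z$. All of these are lighter
than $Z^{-1}$; for $c^{-1}$ this holds because
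\[
o(Z_0^{-1})=\omega^{\omega^{o(Z_0)}}<\omega^{\omega^{o(Z)}}=o(Z^{-1}).
\]
The ordinals below $o(Z^{-1})$ are closed under natural sums and
products. Hence every term of $f_Z^{-1}$ is lighter than $Z^{-1}$.

Next consider a word $W=Z_1^{-1}\cdots Z_r^{-1}\gamma$ of $Y$. Let $f_W$
be the product of the series attached to its letters, so that
$([W],f_W)\in\cF$. If all the $Z_i$ are flat, then $f_W$ consists of the
single term $[W]$, in degree $\deg\gamma$. Otherwise, each term of $f_W$
is a finite sum of products with one factor for each letter of $W$. Each
factor is either the value of that letter or lighter than it, and at
least one factor is lighter. So each product is lighter than $W$. Since
$o(W)$ is a power of $\omega$, every term of $f_W$ is lighter than $W$.

Finally let $f_Y$ be the sum of the series $f_W$ over the words of $Y$,
and fix $j\in\Z$. The term of degree $j$ in each $f_W$ is the value of a
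formula of weight at most $o(W)$. To prove (ii), it suffices to find one
word for which the weight can be taken strictly smaller. If some word
contains a letter $Z^{-1}$ with $Z$ not flat, then that word will do.
Otherwise, as $Y$ is not flat, some word ends in a letter of nonzero
degree, whereas the first word ends in $e$. For one of these two words
the term of degree $j$ is $0$, the value of the empty formula. This
proves (ii).

\emph{Step 4: conclusion.} Take $Y=X$. Since $[X]\ne0$, Lemma
\ref{Lseries}(b) gives $f_X\ne0$. The lowest nonzero term of $f_X$ is
lighter than $X$ by (ii), so it is a unit by \eqref{Eminimal}. By Lemma
\ref{Lseries}(c), $[X]$ is a unit. This contradiction completes the
proof.
\end{proof}

\begin{Thm}\label{Textension}
Let $N$ be a normal subgroup of $G$. If $N\in\cA_K$ and $G/N$ is locally
indicable, then $G\in\cA_K$.
\end{Thm}
\begin{proof}
Put $S=\cR(KN)$. Conjugation by $G$ preserves $S$ and permutes its
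finitely many primitive central idempotents. By Lemma \ref{Lbasic}(c) we
may pass to a subgroup of finite index containing $N$, and so assume
that $G$ fixes all of them. They are then central projections of
$\cU(G)$.

Let $z$ be one of these idempotents. As $S$ is $*$-regular, the simple
Artinian ring $zS$ contains a primitive idempotent $e$ that is a
projection. For $q=Ng$ put
\[
E_q=eSge\subseteq e\cH(G)e\cap\cU(N)g.
\]
Since $gS=Sg$, we have $E_qE_r\subseteq E_{qr}$ and
$E_q^*=E_{q^{-1}}$. Also $E_q=(eSe')g$, where $e'=geg^{-1}$ is another
primitive idempotent of $zS$. Therefore $E_q\ne0$, and for each nonzero
$w\in eSe'$ there is $w'\in e'Se$ with $ww'=e$ and $w'w=e'$. The element
$g^{-1}w'\in E_{q^{-1}}$ is then inverse to $wg$. So Proposition
\ref{Pfield} applies. Let $D$ be the smallest skew field in $e\cH(G)e$
that contains all the $E_q$. By minimality, $D^*=D$.

Choose $a_1,\dots,a_d\in Se$ and $b_1,\dots,b_d\in eS$ with
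$b_ia_j=\delta_{ij}e$ and $\sum_ia_ib_i=z$. The map
$x\mapsto(b_ixa_j)$ is an isomorphism from $z\cU(G)$ onto
$\Mat_d(e\cU(G)e)$. Let $T_z$ be the preimage of $\Mat_d(D)$, a simple
Artinian ring. Because $eSe\subseteq D$, the ring $T_z$ is the additive
span of $SDS$. Hence it is stable under adjoints and contained in
$\cH(G)$. It contains $zSg$ for every $g\in G$, because
$b_iSga_j\subseteq E_{Ng}$.

It follows that $T=\bigoplus_zT_z$ is a semisimple $*$-regular subring
of $\cH(G)$ containing $KG$. Thus $\cR(KG)\subseteq T$, and
$G\in\cA_K$.
\end{proof}

Taking $N=1$, so that $S=K$ and $e=1$, the proof shows that $\cR(KG)$ is
a skew field when $G$ is locally indicable.

\begin{proof}[Proof of Theorem \ref{Tmain}]
Locally indicable groups lie in $\cA_{\C}$ by Theorem \ref{Textension}
with $N=1$. Now apply parts (c) and (d) of Lemma \ref{Lbasic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tclass}]
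Call a group $G$ \emph{admissible} if either $\cR(KG)$ is not Artinian
or $G\in\cA_K$. By parts (a) and (b) of Lemma \ref{Lbasic}, a directed
union of admissible groups is admissible. Let $\mathcal Q$ be the class
of groups $Q$ with the following property: whenever $N$ is an admissible
normal subgroup of a group $G$ and $G/N\cong Q$, the group $G$ is
admissible. Taking preimages in $G$, we see that $\mathcal Q$ is closed
under extensions and directed unions.

If $N$ is an admissible normal subgroup of $G$ and $\cR(KG)$ is
Artinian, then $N\in\cA_K$ by Lemma \ref{Lbasic}(a). So $\mathcal Q$
contains the finite groups by Lemma \ref{Lbasic}(c), and the locally
indicable groups by Theorem \ref{Textension}. Therefore
$\cX\subseteq\mathcal Q$. Taking $N=1$ shows that every group in $\cX$
is admissible, and Lemma \ref{Lbasic}(d) finishes the proof.
\end{proof}

\section{Twisted determinants and Brown measures}\label{Stwisted}

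Let $\varphi\colon G\to\Z$ be surjective, with kernel $N$. For a matrix
$A$ over $\C G$ and $t>0$, let $A(t)$ be obtained from $A$ by replacing
each $g\in G$ with $t^{\varphi(g)}g$. The $L^2$-Alexander torsion is
built from the functions $t\mapsto\Delta(A(t))$. Liu proved that they
are continuous when $G$ is residually finite \cite{Liu}, and Friedl and
L\"uck compared their degrees with $L^2$-Euler characteristics
\cite{FL}.

Suppose that $\cR(\C G)$ is a skew field contained in $\cH(G)$; this
holds for every locally indicable group. Then $D=\cR(\C N)$ is also a
skew field. Choose $s\in G$ with $\varphi(s)=1$. The sum
$\Lambda=\sum_{j\in\Z}Ds^j$ is direct, since its summands are
homogeneous of distinct degrees, and so $\Lambda$ is a skew Laurent
polynomial ring containing $\C G$. For $A\in\Mat_n(\C G)$ put
\[
k(A)=\dim_D(\Lambda^n/A\Lambda^n).
\]
This is the von Neumann dimension over $N$ of the cokernel of $A$.

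\begin{Thm}\label{Ttwisted}
With these assumptions, let $A\in\Mat_n(\C G)$ be injective on
$\ell^2(G)^n$. Then $k=k(A)$ is finite, and there are $C>0$, $m\in\Z$
and a measure $\nu$ of mass $k$ on $(0,\infty)$ such that
$\int|\log r|\,d\nu(r)<\infty$ and
\[
\Delta(A(t))=C\,t^m\exp\int\log^+(tr)\,d\nu(r)\qquad\text{for all }t>0.
\]
Consequently $\log\Delta(A(t))$ is a finite convex function of $\log t$.
Moreover $\Delta(A(t))/t^m$ has a finite nonzero limit as $t\to0$, and
so does $\Delta(A(t))/t^{m+k}$ as $t\to\infty$.
\end{Thm}
\begin{proof}
Twisting extends to an automorphism of $\Lambda$ that fixes $D$ and
sends $s$ to $ts$. By the Euclidean algorithm, there is a product $U$ of
elementary and permutation matrices over $\Lambda$ such that $UA$ is
upper triangular. The diagonal entries $p_i$ of $UA$ are nonzero,
because $A$ is invertible over $\cU(G)$. By (H1) and (H3) we have
$\Delta(U(t))=1$ and $\Delta(A(t))=\prod_i\Delta(p_i(t))$. Also
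$k(A)=\sum_i\dim_D(\Lambda/p_i\Lambda)$. So it suffices to treat a
single nonzero element
\[
p=cs^m(1+b_1+\dots+b_k),
\]
where $0\ne c\in D$, $b_j\in Ds^j$, and $b_k\ne0$ if $k>0$. Here
$k=\dim_D(\Lambda/p\Lambda)$ and $C=\Delta(c)>0$. The case $k=0$ is
clear, so assume $k>0$.

Let $B$ be the $k\times k$ matrix with first row
$(-b_1,-b_2s^{-1},\dots,-b_ks^{1-k})$, with $s$ in each position of the
subdiagonal, and with zeros elsewhere. It is homogeneous of degree $1$.
In $1-tB$, add to column $i$ the product of column $i+1$ with $ts$, for
$i=k-1,\dots,1$ in turn. The result is upper triangular with diagonal
$(1+\sum_jt^jb_j,1,\dots,1)$. Hence by Lemma \ref{LJensen},
\[
\Delta(p(t))=C\,t^m\Delta(1-tB)
=C\,t^m\exp\int\log^+(t|\lambda|)\,d\mu_B(\lambda).
\]
Since $b_k$ is a unit of $\Lambda$, the matrix $B$ is invertible over
$\Lambda\subseteq\cH(G)$. So $\Delta(B)>0$, and $\log|\lambda|$ is
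$\mu_B$-integrable by (H2). Take for $\nu$ the image of $\mu_B$ under
$\lambda\mapsto|\lambda|$.

Convexity is immediate from the formula. The two limits follow from
dominated convergence and the identity
$\log^+(tr)=\log t+\log r+\log^+(1/tr)$.
\end{proof}

For a general operator, an atom of the Brown measure need not come from
an eigenvalue. For our groups it always does.

\begin{Prop}\label{PBrown}
Let $G\in\cA_{\C}$, let $A\in\Mat_n(\cR(\C G))$ and let $\lambda\in\C$.
Then for all sufficiently large $r$,
\[
\mu_A(\{\lambda\})=\dim_{\cN(G)}\ker(A-\lambda)^r.
\]
\end{Prop}
\begin{proof}
We may assume that $\lambda=0$. Let $R=\Mat_n(\cR(\C G))$. Since $R$ is
semisimple, the projections onto the kernels of the powers $A^r$ are
eventually equal to a single projection $p\in R$, and $Ap=pAp$. The
operator $pAp$ is nilpotent, so by (H3) its Brown measure is
$\tr(p)\delta_0$.

Put $A'=(1-p)A(1-p)$. If $x\in(1-p)R(1-p)$ and $A'x=0$, then $Ax\in pR$.
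Hence $x$ is annihilated by a power of $A$, so $x\in pR$ and $x=0$. Thus
$A'$ is a unit of the Artinian ring $(1-p)R(1-p)$, and $\Delta(A')>0$ by
(H1). By (H2), $\mu_{A'}$ has no atom at $0$, and the result follows
from (H3).
\end{proof}

In particular, for the groups in Theorem \ref{Tmain} and Corollary
\ref{CC}, a matrix over $\C G$ whose Brown measure is concentrated at
$0$ is nilpotent.

\end{document}
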